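\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Roman{mainThm}}
\newtheorem*{IntroThm}{Theorem}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\qbar}{\overline{\mathbb{Q}}}
\newcommand{\ovfp}{\overline{\mathbb{F}}_p}
\newcommand{\afp}{\mathbb{A}_f^p}
\newcommand{\Ag}{\mathcal{A}}
\newcommand{\Sh}{\mathscr{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gm}{\widehat{\mathbb{G}}_m}
\newcommand{\can}{\mathrm{can}}
\newcommand{\hfal}{h_{\mathrm{Fal}}}
\DeclareMathOperator{\spec}{Spec}
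\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Lie}{Lie}

\title{On ordinary Hecke orbits and canonical lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of van Hoften's theorem that ordinary prime-to-$p$ Hecke orbits are Zariski dense in the special fibers of Shimura varieties of Hodge type at hyperspecial level. The proof uses no monodromy groups and no isocrystals. They are replaced by an algebraicity theorem for the canonical lifts of a subvariety that is linear in Serre--Tate coordinates, which we prove with an auxiliary polynomial. The algebraicity theorem also implies Chai's Tate-linear conjecture.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
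Fix a prime $p$ and an integer $N \ge 3$ prime to $p$, and write $\Ag$ for the Siegel moduli scheme over $\Z_{(p)}$ of principally polarised abelian varieties of dimension $g$ with level $N$ structure. The \emph{prime-to-$p$ Hecke orbit} of a geometric point consists of the points that can be reached from it by an isogeny of degree prime to $p$ respecting the polarisations up to a scalar. Over $\mathbb{C}$ these orbits are dense by weak approximation. In characteristic $p$ only the orbit of an ordinary point can be dense, and Chai showed that it always is.
\begin{IntroThm}[Chai \cite{Chai95}]
Every ordinary point of $\Ag(\ovfp)$ has Zariski dense prime-to-$p$ Hecke orbit in $\Ag_{\ovfp}$.
\end{IntroThm}
Van Hoften \cite{vH} extended this to Shimura varieties of Hodge type. We give a new proof of his theorem, which reduces it to the statement over $\mathbb{C}$.

\subsection{Main results}
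Consider a Shimura datum $(G,X)$ of Hodge type, a prime $v \mid p$ of its reflex field $E$, and a level $K^pK_p$ with $K_p$ hyperspecial and $K^p$ sufficiently small. Let $\Sh$ be the canonical integral model over $\cO_{E,(v)}$ of \cite{Kisin,KMP}. A suitable Hodge embedding gives a morphism $\iota:\Sh \to \Ag$, and a point $x \in \Sh(\ovfp)$ is called ordinary if $\iota(x)$ is.
\begin{mainThm}[van Hoften] \label{Thm:Ordinary}
Assume $E_v=\qp$, and let $x \in \Sh(\ovfp)$ be ordinary. Then the prime-to-$p$ Hecke orbit of $x$ is Zariski dense in $\Sh_{\ovfp}$.
\end{mainThm}
The prime $p=2$ is allowed. Earlier cases are due to Shankar \cite{Shankar} and Maulik--Shankar--Tang \cite{MST}. We know of two proofs for general Shimura data of Hodge type: the original one in \cite{vH}, and that of D'Addezio--van Hoften \cite{DvH}, which treats all central leaves when $p>2$. Both begin by showing that the closure $Z$ of the orbit is linear in Serre--Tate coordinates, and then bound its dimension in four steps. They compute the $\ell$-adic monodromy group of $Z$, pass to the overconvergent $p$-adic monodromy group using \cite{DA20}, pass to the convergent one using D'Addezio's proof of the parabolicity conjecture \cite{DA23}, and compare the unipotent radical of the latter with the formal completion of $Z$. This comparison uses either the global Serre--Tate coordinates of \cite{Chai03} or Cartier--Witt stacks.

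We keep the linearity, for which we include a short proof, and replace all four steps by the counting argument of Section \ref{Sec:Algebraicity}. Besides the basic properties of $\Sh$ listed in Section \ref{Sec:Models}, the results that we quote are classical Serre--Tate theory, weak approximation, the main theorem of complex multiplication, and two standard inequalities for the Faltings height. No result of \cite{vH} or \cite{DvH} is used.

\subsection{An algebraicity theorem}
The formal completion of $\Ag$ at an ordinary point $z \in \Ag(\ovfp)$ is a formal torus over $W=W(\ovfp)$, whose identity section is the canonical lift $z^{\can} \in \Ag(W)$. A subvariety $Z \subset \Ag_{\ovfp}$ through $z$ is \emph{linear at $z$} if its formal completion $Z^{/z}$ is the special fiber of a formal subtorus $T$.
\begin{mainThm} \label{Thm:Algebraicity}
Let $Z \subset \Ag_{\ovfp}$ be an irreducible closed subvariety of dimension $e$ that is linear at some ordinary point $z$. Then there is a closed subscheme of $\Ag_{\Q}$ of dimension at most $e$ that contains $y^{\can}$ for every ordinary $y \in Z(\ovfp)$.
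\end{mainThm}
The problem of algebraising the formal lift of such a $Z$ was raised by Chai \cite[Sec.~7]{Chai03}, following work of Moonen \cite{Moonen}, as an approach to his \emph{Tate-linear conjecture} that $Z$ comes from a special subvariety. Jiang proved this conjecture inside products of GSpin Shimura varieties \cite{JiangI} and in several further cases \cite{JiangII}, including proper $Z$ with unramified $p$-adic monodromy. His proofs rely on the parabolicity conjecture. We deduce the general case, which as far as we know was open, in Corollary \ref{Cor:TateLinear}.

\subsubsection{An overview of the proof of Theorem \ref{Thm:Algebraicity}}
Let $P$ be an integer polynomial in affine coordinates on $\Ag$, whose degree and logarithmic height are at most $k$. Suppose that its restriction to $T$ is $p^m u$, where $u \bmod p$ vanishes to finite order $o$ at $z$. We prove that
\[
o \ll k+m \qquad \text{and} \qquad m \ll k\log(o+2).
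\]
The first inequality is B\'ezout's theorem on $Z$, combined with the stability of $T$ under the canonical lift of Frobenius. The second is the product formula for the value of $P$ at a torsion point of $T$. Together they give $m+o \ll k \log k$. If the Zariski closure of $T$ had dimension greater than $e$, the pigeonhole principle would produce a $P$ with $m+o \gg k^{1+1/(e+1)}$.

\subsection{A sketch of the proof of Theorem \ref{Thm:Ordinary}}
Let $Z$ be the closure of the orbit of $x$. At an ordinary point of $Z$, rational points of the Frobenius torus give Hecke operators fixing that point. Their $p$-adic limits include the maps $t \mapsto t^{1+p^n}$ of the Serre--Tate torus for large $n$, and this forces each component of $\iota(Z)$ to be linear at a general point. By Theorem \ref{Thm:Algebraicity}, the canonical lifts of the points of the orbit lie on a variety of dimension at most $\dim Z$. Up to isogenies of bounded degree, these lifts contain a Hecke orbit in the generic fiber of $\Sh$. Hence $Z$ has full dimension.

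\subsection{Outline}
Sections \ref{Sec:IntModels} and \ref{Sec:SerreTate} contain preliminaries on integral models and on Serre--Tate coordinates. Theorem \ref{Thm:Algebraicity} is proved in Section \ref{Sec:Algebraicity}, which involves only $\Ag$. In Section \ref{Sec:Local} we study Hecke-stable subschemes near an ordinary point, and in Section \ref{Sec:Proof} we deduce Theorem \ref{Thm:Ordinary}.

\subsection{Acknowledgements}
The idea of linearising $Z$ by means of local stabilisers and rigidity is due to Chai and Oort \cite{Chai08,CO}, and was carried out for Hodge type in \cite{vH}. Frobenius tori were introduced by Serre \cite{Serre}. The lemmas of Section \ref{Sec:SerreTate} and the propositions of Section \ref{Sec:Local} are known in substance, and we prove them to keep the argument self-contained. Section \ref{Sec:Algebraicity} follows the usual pattern of a transcendence proof. Its closest models are the proof of the Mahler--Manin conjecture \cite{BDGP}, which also exploits the slow growth of heights under isogeny, and algebraicity criteria such as those of Bost \cite{Bost}.

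\section{Integral models and Hecke orbits} \label{Sec:IntModels}
In this section we list the properties of $\Sh$ that we need and treat Hecke orbits in characteristic zero.

Let $\Omega$ be an algebraic closure of $W[1/p]$, with ring of integers $\cO_{\Omega}$ and absolute value normalised by $|p|=1/p$. We take $\qbar \subset \Omega$ and fix an isomorphism $\Omega \simeq \mathbb{C}$. A superscript $/z$ denotes formal completion at an $\ovfp$-point $z$; the schemes $\Ag$ and $\Sh$ are base changed to $W$ before completing.

\subsection{The integral models} \label{Sec:Models}
We use a Hodge embedding $G \subset \GSp(V)$ for which $K_p$ preserves a self-dual lattice. Zarhin's trick provides one without changing the ordinary locus. It is enough to prove Theorem \ref{Thm:Ordinary} after shrinking $K^p$, so we assume that $K^p$ lies in the principal congruence subgroup $\mathcal{K}^p \subset \GSp(V)(\afp)$ of level $N$. Put $d=\dim X$. The first two facts below are part of the construction of $\Sh$ in \cite[Sec.~2.3]{Kisin}, and in \cite{KMP} for $p=2$. The third is \cite[Lem.~2.2.5]{Kisin} together with \cite[Cor.~4.1.11]{MP}.
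\begin{itemize}
\item[(S1)] The scheme $\Sh$ is smooth of relative dimension $d$, and $\iota:\Sh_W \to \Ag_W$ is finite.
\item[(S2)] The limits over all levels away from $p$ are a pro-\'etale $K^p$-torsor $\Sh_{\infty} \to \Sh$ and a pro-\'etale $\mathcal{K}^p$-torsor $\Ag_{\infty} \to \Ag$. The actions extend to $G(\afp)$ and $\GSp(V)(\afp)$ respectively, and $\iota$ lifts to a $G(\afp)$-equivariant map $\iota:\Sh_{\infty} \to \Ag_{\infty}$.
\item[(S3)] Every $G(\afp)$-orbit in $\Sh_{\infty}(\ovfp)$ has a point above each connected component of $\Sh_{\ovfp}$.
\end{itemize}
The scheme $\Ag_{\infty}$ classifies triples $(A,\lambda,\eta)$ up to prime-to-$p$ isogeny, where $\lambda$ is a prime-to-$p$ polarisation up to $\Z_{(p)}^{\times}$ and $\eta$ is a symplectic similitude from $V \otimes \afp$ to the rational prime-to-$p$ Tate module of $A$. The group acts by precomposition on $\eta$.

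\subsubsection{} \label{Sec:Stable}
For a point $y$ of $\Sh$ with values in $\ovfp$, $\cO_{\Omega}$ or $\Omega$, the prime-to-$p$ Hecke orbit $H(y)$ is the image in $\Sh$ of the $G(\afp)$-orbit of a lift of $y$ to $\Sh_{\infty}$. A closed subscheme $Z \subset \Sh_W$ is \emph{Hecke-stable} if its inverse image in $\Sh_{\infty,W}$ is stable under $G(\afp)$. Equivalently, its two pullbacks along each of the finite \'etale Hecke correspondences $\Sh' \rightrightarrows \Sh$ agree. Since \'etale pullback commutes with taking reduced closures, the reduced closure of an orbit is Hecke-stable.

\subsection{Hecke orbits in characteristic zero}
We use weak approximation in the following form.
\begin{Thm}[{\cite[Thm.~7.9]{PR}}] \label{Thm:WA}
Let $J$ be a connected linear algebraic group over $\Q$ and let $\Sigma$ be a finite set of places. The closure of $J(\Q)$ in $\prod_{w \in \Sigma} J(\Q_w)$ has finite index, and is therefore open.
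\end{Thm}
\begin{Lem} \label{Lem:CharZero}
For every $y \in \Sh(\Omega)$, the Zariski closure of $H(y)$ in $\Sh_{\Omega}$ has dimension $d$.
\end{Lem}
\begin{proof}
Write $y=[h,a] \in G(\Q) \backslash X \times G(\mathbb{A}_f)/K^pK_p$. If $\gamma \in G(\Q) \cap a_pK_pa_p^{-1}$, then $[\gamma h,a]=[h,\gamma^{-1}a]$ lies in $H(y)$. By Theorem \ref{Thm:WA} for $\Sigma=\{p,\infty\}$, the closure of the set of these $\gamma$ in $G(\mathbb{R})$ contains the identity component. So the closure of $H(y)$ contains the connected component of $y$.
\end{proof}

\section{Serre--Tate coordinates and Frobenius} \label{Sec:SerreTate}
Throughout this section $z \in \Ag(\ovfp)$ is an ordinary point with abelian variety $A_z$. In Section \ref{Sec:Classical} we describe the torsion points of $\Ag^{/z}$. In Section \ref{Sec:Torus} we introduce the Frobenius torus of $z$, and in Section \ref{Sec:Lift} the canonical lift of Frobenius.

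\subsection{Classical Serre--Tate theory} \label{Sec:Classical}
We recall the content of \cite[Thm.~1.2.1, Thm.~2.1]{Katz}. Deforming abelian varieties and their homomorphisms is the same as deforming the associated $p$-divisible groups and their homomorphisms. If $L=T_pA_z(\ovfp)$, there is a functorial isomorphism
\[
\Ag^{/z} \simeq \Hom(\Sym^2 L,\gm),
\]
which sends a deformation to the class of the connected-\'etale sequence of its $p$-divisible group. Explicitly, view a point $t$ as a map $L \to \Hom(L,\gm)$. With the appropriate sign convention, its $p$-divisible group is
\begin{equation} \label{Eq:Pushout}
\bigl(\Hom(L,\mu_{p^{\infty}}) \oplus L[1/p]\bigr) \big/ \{(t(l),l) : l \in L\}.
\end{equation}
The identity section is $z^{\can}$, and all endomorphisms of $A_z$ lift to it. For $a \in \zp$ we write $[a]$ for the map $t \mapsto t^a$.

Let $B$ be the abelian variety over $\Omega$ defined by $z^{\can}$. Then $T_pB=L' \oplus L$ with $L'=\Hom(L,\zp(1))$, and the automorphism group of $A_z[p^{\infty}]$ is $\GL(L') \times \GL(L)$. The automorphisms that preserve the polarisation up to a scalar act continuously on $\Ag^{/z}$, by changing the identification of the special fiber. Let $\nu$ be the cocharacter of $\GL(T_pB)$ with weight $1$ on $L'$ and weight $0$ on $L$. By \eqref{Eq:Pushout}, the automorphism $\nu(a)$ acts as $[a]$ for $a \in \zp^{\times}$.

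\subsubsection{}
The Tate module $\Lambda$ of the torus $\Ag^{/z}$ consists of the symmetric elements of $\Hom(L,L')$, which we view as square-zero endomorphisms of $T_pB$. The torsion subgroup of $\Ag^{/z}(\cO_{\Omega})$ is $\Lambda[1/p]/\Lambda$. We write $z_{\xi}$ for the point defined by $\xi \in \Lambda[1/p]$, and $B_{\xi}$ for its abelian variety over $\Omega$. The next lemma is the usual description of quasi-canonical lifts; compare the unipotent actions of \cite{Howe} and \cite[Sec.~4]{vH}.
\begin{Lem} \label{Lem:Torsion}
There is a $p$-power quasi-isogeny $B_{\xi} \dashrightarrow B$, compatible with polarisations and level structures, that identifies $T_pB_{\xi}$ with $(1+\xi)T_pB$. If $p^n\xi \in \Lambda$, then $p^n$ times its inverse is an isogeny $B \to B_{\xi}$ of degree $p^{2gn}$.
\end{Lem}
\begin{proof}
Suppose that $p^n\xi \in \Lambda$. Multiplication by $p^n$ on $\Hom(L,\mu_{p^{\infty}}) \oplus L[1/p]$ induces isogenies in both directions between the groups \eqref{Eq:Pushout} for $t=z_{\xi}$ and for $t=z^{\can}$. They lift multiplication by $p^n$ on $A_z$, so they come from isogenies of abelian schemes. Dividing by $p^n$ gives mutually inverse quasi-isogenies. These lift the identity of $A_z$, so they respect polarisations and level structures. They identify $T_pB_{\xi}$ with $L'+\{(\xi l,l) : l \in L\}=(1+\xi)T_pB$.
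\end{proof}

\subsection{The Frobenius torus} \label{Sec:Torus}
Choose $q$ with $z \in \Ag(\mathbb{F}_q)$, and let $\pi$ be the $q$-Frobenius endomorphism of $A_z$. It is semisimple, and $\pi^{\dagger}\pi=q$ for the Rosati involution $\dagger$. Let $I$ be the Zariski closure of $\pi^{\Z}$ in the $\Q$-torus of units of $\Q[\pi]$. We always replace $q$ by a power so that $I$ is connected; further powers do not change $I$. Note that $\gamma^{\dagger}\gamma$ is a scalar for every point $\gamma$ of $I$. Since $\pi$ lifts to $B$, we may view $I$ as a subgroup of $\GL(H_1(B(\mathbb{C}),\Q))$.
\begin{Lem} \label{Lem:Torus}
\begin{enumerate}
\item The cocharacter $\nu$ factors through $I_{\qp}$.
\item There is a number field $F \subset \qbar$ such that $z^{\can} \in \Ag(F)$ and such that $\gal(\qbar/F)$ acts on $T_pB$ through $I(\qp)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The endomorphism $\pi$ acts on $L$ as an automorphism, and hence on $L'$ as $q$ times an automorphism. So its eigenvalues $\alpha_1,\dots,\alpha_g$ on $L'$ have absolute value $|q|$, and its eigenvalues $\alpha_{g+1},\dots,\alpha_{2g}$ on $L$ are units. In a basis of eigenvectors, $I_{\Omega}$ is cut out of the diagonal torus by the characters $(n_i) \in \Z^{2g}$ with $\prod \alpha_i^{n_i}=1$. Taking absolute values gives $n_1+\dots+n_g=0$ for such a character. Thus $I_{\Omega}$ contains the cocharacter that has weight $1$ on the eigenspaces of the non-units and weight $0$ on the others. This proves (1).

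Since $\pi$ is zero on $\Lie A_z$, its $g$ eigenvalues on $\Lie B$ are the non-units. So the cocharacter just described is also the Hodge cocharacter of $B$, and the Mumford--Tate group of $B$ is contained in the torus $I$. By the theory of complex multiplication \cite[Sec.~10--12]{Milne}, a polarised abelian variety whose Mumford--Tate group is a torus has a model over a number field, over a finite extension of which the Galois action on $T_pB$ is through the $\qp$-points of that torus. This proves (2).
\end{proof}

\subsection{The canonical lift of Frobenius} \label{Sec:Lift}
A \emph{chart} is an affine open $U=\spec R \subset \Ag$ whose special fiber is nonempty and ordinary. Since $\Ag$ is quasi-projective, any two ordinary points lie in a common chart. Over the $p$-adic completion $\widehat{R}$, dividing the universal abelian scheme $A$ by the connected part of $A[p]$ defines an endomorphism $\varphi$ of $\widehat{R}$ that lifts the absolute Frobenius.

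If $T \subset \Ag^{/z}$ is a formal subtorus, then $\cO(T)$ also has a Frobenius lift $\varphi$, which is the Witt vector Frobenius on $W$ and raises characters to the $p$-th power. For $z \in U(\ovfp)$, the restriction map $\widehat{R} \to \cO(T)$ commutes with $\varphi$. For $T=\Ag^{/z}$ this is \cite[Lem.~4.1.2]{Katz}, and the general case follows. When $T$ is trivial, the restriction map is evaluation at $z^{\can}$.

On a $p$-torsion-free ring with a Frobenius lift $\varphi$ we have the operator $\delta(f)=(\varphi(f)-f^p)/p$ of Joyal and Buium; see \cite{BG} for its relation to canonical lifts. The restriction maps above commute with $\delta$. For $m \ge 1$ we have $\delta(p^mu)=p^{m-1}(\varphi(u)-p^{m(p-1)}u^p)$, and the second factor is congruent to $u^p$ modulo $p$. By induction,
\begin{equation} \label{Eq:Delta}
\delta^m(p^mu) \equiv u^{p^m} \pmod p \qquad \text{for all } m \ge 0.
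\end{equation}

The next lemma is a weak form of the overconvergence of the canonical subgroup.
\begin{Lem} \label{Lem:Overconvergent}
Let $s=(s_1,\dots,s_r)$ generate the $\Z_{(p)}$-algebra $R$. There are an integer $c \ge 1$ and polynomials $a_{ij}$ over $\Z_{(p)}$ with $\deg a_{ij} \le cj$ such that
\[
\varphi(s_i)=s_i^p+\sum_{j \ge 1} p^j a_{ij}(s) \quad \text{in } \widehat{R}.
\]
\end{Lem}
\begin{proof}
An open and closed subscheme of $A[p]$ is an idempotent in a finite locally free algebra. So the isotropic open and closed subgroups $C \subset A[p]$ of order $p^g$ are classified by an affine $U$-scheme of finite type. The locus where $A/C$ also lies in $U$ is an affine open $\spec R'$, because $\Ag$ is separated. Where $p$ is nilpotent, the connected part of $A[p]$ is the unique choice for $C$, and then $A/C$ lies in $U$. Hence $R \to R'$ is an isomorphism modulo every power of $p$, and $\varphi$ is induced by the second map $R \to R'$, given by $A/C$.

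Since $R'=R+pR'$, we can write $R'=R[w_1,\dots,w_l]$ with $w_j \in pR'$. Choose polynomials with
\[
w_j=pQ_j(s,w), \qquad \varphi(s_i)=s_i^p+pD_i(s,w),
\]
and let $c \ge 1$ bound their degrees. Given a polynomial $D$, replace one factor $w_j$ by $pQ_j(s,w)$ in each monomial of $D(s,w)$ that involves $w$. This gives $D(s,w)=D(s,0)+pD'(s,w)$ with $\deg D' \le \deg D+c$. Apply this to $D_i$, then to $D_i'$, and so on.
\end{proof}

\section{Algebraicity of linear subvarieties} \label{Sec:Algebraicity}
In this section we prove Theorem \ref{Thm:Algebraicity}. After fixing notation, we establish the two inequalities of the introduction in Sections \ref{Sec:Zero} and \ref{Sec:Height}, and combine them in Section \ref{Sec:Pigeonhole}.

\subsection{Setup}
Let $Z$, $z$ and $e$ be as in Theorem \ref{Thm:Algebraicity}. Let $T \subset \Ag^{/z}$ be the formal subtorus with special fiber $Z^{/z}$, and let $\Lambda_T \subset \Lambda$ be its Tate module. If $1+t_1,\dots,1+t_e$ is a basis of the characters of $T$, then
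\[
\cO(T)=W[[t_1,\dots,t_e]], \qquad \cO(T)/p=\widehat{\cO}_{Z,z}.
\]
Write $\mathfrak{m}=(p,t_1,\dots,t_e)$. Fix a chart $U=\spec R$ containing $z$, with generators $s_1,\dots,s_r$ of $R$. Choose $q$ as in Section \ref{Sec:Torus} and such that $Z$ is defined over $\mathbb{F}_q$.
\begin{Lem} \label{Lem:Descent}
\begin{enumerate}
\item The space $\Lambda_T[1/p]$ is stable under conjugation by $I(\qp)$.
\item For $M \ge 1$, the image of $R$ in $\cO(T)/\mathfrak{m}^M$ has at most $q^{M^{e+1}}$ elements.
\end{enumerate}
\end{Lem}
\begin{proof}
The $q$-Frobenius $\sigma$ of $W$ acts on $\Ag_W$ and preserves $z$ and $Z$. It therefore acts semilinearly on $\cO(\Ag^{/z})$, fixing the image of $R$. It acts on $L$ by $\pi$, so by functoriality it acts on the character group $\Sym^2L$ by $\Sym^2\pi$. A character is trivial on $T$ if and only if it is trivial on $Z^{/z}$, so $\sigma$ preserves the group of such characters.

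It follows that their annihilator $\Lambda_T[1/p]$, viewed as a space of bilinear forms on $L$, is stable under $\xi \mapsto q\,\xi(\pi^{-1}\cdot,\pi^{-1}\cdot)$. This map is conjugation by $\pi$, because $\pi^{\dagger}=q\pi^{-1}$. As $\pi^{\Z}$ is Zariski dense in $I$, we get (1).

It also follows that $\sigma$ acts on $\cO(T)$. A $\sigma$-linear map on an $\ovfp$-vector space of dimension $n$ has at most $q^n$ fixed points. Applying this to the spaces $\mathfrak{m}^i/\mathfrak{m}^{i+1}$ with $i<M$, whose dimensions add up to at most $M^{e+1}$, gives (2).
\end{proof}

\subsubsection{}
For $k \ge 1$, we say that $P \in \Z[X_1,\dots,X_r]$ has \emph{size at most $k$} if $\deg P \le k$ and the absolute values of its coefficients add up to at most $\exp(k)$. Let $P_T \in \cO(T)$ be the restriction of $P(s_1,\dots,s_r)$. If $P_T \neq 0$, write
\[
P_T=p^{m(P)}u \qquad \text{with } u \in \cO(T) \setminus p\,\cO(T),
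\]
and let $o(P)$ be the order of vanishing at the origin of $\bar{u} \in \ovfp[[t_1,\dots,t_e]]$. The constants implied by $\ll$ depend only on the data fixed above, and never on $P$ or $k$.

\subsection{A zero estimate} \label{Sec:Zero}
The degree bound in the next proof is a version for $\delta$ of the fact that overconvergent Frobenius lifts give rise to overconvergent Witt vectors, see \cite{DLZ}.
\begin{Prop} \label{Prop:Zero}
If $P$ has size at most $k$ and $P_T \neq 0$, then $o(P) \ll k+m(P)$.
\end{Prop}
\begin{proof}
Let $c$ and $a_{ij}$ be as in Lemma \ref{Lem:Overconvergent}. Give the ring $\zp\langle X_1,\dots,X_r\rangle$ of restricted power series the Frobenius lift $\varphi(X_i)=X_i^p+\sum_j p^ja_{ij}(X)$. Then the map to $\cO(T)$ given by $X_i \mapsto s_i$ commutes with $\varphi$, and hence with $\delta$. For $a,b \ge 0$ put
\[
\mathcal{P}(a,b)=\Bigl\{\sum_{j \ge 0} p^jQ_j \; : \; Q_j \in \zp[X], \ \deg Q_j \le a+bj\Bigr\}.
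\]
Equivalently, a series lies in $\mathcal{P}(a,b)$ if each monomial whose coefficient has valuation $j$ has degree at most $a+bj$. We have $\mathcal{P}(a,b)\mathcal{P}(a',b) \subset \mathcal{P}(a+a',b)$ and $\varphi(X_i) \in \mathcal{P}(p,c)$.

Let $Q=\sum p^jQ_j \in \mathcal{P}(a,b)$ with $b \ge c$. Then $\varphi(p^jQ_j) \in p^j\mathcal{P}(pa+pbj,c) \subset \mathcal{P}(pa,pb)$. So $\varphi(Q)$ and $Q^p$ both lie in $\mathcal{P}(pa,pb)$, and dividing their difference by $p$ gives
\[
\delta(Q) \in \mathcal{P}(p(a+b),pb).
\]
Put $m=m(P)$. Starting from $P \in \mathcal{P}(k,c)$, we find by induction that $\delta^m(P) \in \mathcal{P}(p^m(k+cm),p^mc)$. In particular $\delta^m(P) \bmod p$ is a polynomial of degree at most $p^m(k+cm)$.

By \eqref{Eq:Delta}, this polynomial restricts to $\bar{u}^{p^m}$ on $Z^{/z}$. It is therefore nonzero on the irreducible variety $Z \cap U \subset \mathbb{A}^r_{\ovfp}$, and it vanishes to order $p^mo(P)$ at the smooth point $z$. B\'ezout's theorem gives
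\[
p^m o(P) \le \deg(Z \cap U) \cdot p^m(k+cm). \qedhere
\]
\end{proof}

\subsection{A height estimate} \label{Sec:Height}
Let $h$ be the absolute logarithmic Weil height on $\qbar$, and let $\hfal$ be the stable Faltings height. We use two facts from \cite[Sec.~3--4]{Faltings}, see also \cite[Ch.~V, Sec.~4]{FC}.
\begin{itemize}
\item[(H1)] For an isogeny $f:A \to A'$ over $\qbar$ we have $\hfal(A') \le \hfal(A)+\frac12 \log \deg f$.
\item[(H2)] For $y \in U(\qbar)$ and all $i$ we have $h(s_i(y)) \ll \max(1,\hfal(A_y))$.
\end{itemize}
The second is usually stated for the Weil height $h_{\Ag}$ of a projective embedding of $\Ag_{\Q}$ by modular forms: it differs from a positive multiple of $\hfal$ by $O(\log(2+h_{\Ag}))$. This implies (H2), because on each member of a finite open cover of $U_{\Q}$ the function $s_i$ is a ratio of two homogeneous polynomials in the projective coordinates.
\begin{Prop} \label{Prop:Height}
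If $P$ has size at most $k$ and $P_T \neq 0$, then $m(P) \ll k\log(o(P)+2)$.
\end{Prop}
\begin{proof}
Put $m=m(P)$, and let $n \ge 0$ be minimal with $p^n>o(P)$. Then $\bar{u} \notin (t_1^{p^n},\dots,t_e^{p^n})$, so $u$ is nonzero on $T[p^n] \simeq \mu_{p^n}^e$. This scheme is flat over $W$ with reduced generic fiber. Hence $u(z_{\xi}) \neq 0$ for some $\xi \in p^{-n}\Lambda_T$. By Lemmas \ref{Lem:Torsion} and \ref{Lem:Torus} the point $z_{\xi}$ lies in $U(\qbar)$, so
\[
\alpha=P(s(z_{\xi}))=p^mu(z_{\xi})
\]
is a nonzero algebraic number. We estimate its height in two ways.

There is an isogeny $B \to B_{\xi}$ of degree $p^{2gn}$, so (H1) and (H2) give $h(s_i(z_{\xi})) \ll n+1$. Since $P$ has size at most $k$, we get
\[
h(\alpha) \le k+k\sum_i h(s_i(z_{\xi})) \ll k(n+1) \ll k\log(o(P)+2).
\]

Now let $F$ be as in Lemma \ref{Lem:Torus}, and let $\tau \in \gal(\qbar/F)$ act on $T_pB$ by $\gamma \in I(\qp)$. By Lemma \ref{Lem:Torsion}, the point $z_{\xi}$ is obtained from $z^{\can} \in \Ag(F)$ by changing the lattice $T_pB$ to $(1+\xi)T_pB$. So $\tau(z_{\xi})$ is obtained by changing it to
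\[
\gamma(1+\xi)T_pB=(1+\xi')T_pB, \qquad \xi'=\gamma\xi\gamma^{-1}.
\]
Lemma \ref{Lem:Descent}(1) shows that $\xi' \in \Lambda_T[1/p]$. Thus $\tau(z_{\xi})=z_{\xi'}$ is again a point of $T$, and $|\tau(\alpha)|=|p^mu(z_{\xi'})| \le p^{-m}$. The embeddings $F(\alpha) \to \Omega$ that are the identity on $F$ make up a proportion $1/[F:\Q]$ of all embeddings. By the product formula,
\[
h(\alpha)=h(1/\alpha) \ge \frac{m \log p}{[F:\Q]}. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Algebraicity}} \label{Sec:Pigeonhole}
Let $Y \subset \Ag$ be the scheme-theoretic image of $\spec \cO(T)$. It is an integral scheme, and in any chart containing $z$ its ideal consists of the functions that vanish on $T$.
\begin{Prop} \label{Prop:Dimension}
We have $\dim Y_{\Q} \le e$.
\end{Prop}
\begin{proof}
If not, then after renumbering, the images of $s_1,\dots,s_{e+1}$ in $\cO(T)$ are algebraically independent over $\Q$. Let $k$ be a large integer. There are $2^{k^{e+2}}$ polynomials in $X_1,\dots,X_{e+1}$ with degree less than $k$ in each variable and with coefficients in $\{0,\dots,2^k-1\}$. Let $M$ be the largest integer with $q^{M^{e+1}}<2^{k^{e+2}}$, so that
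\[
M \gg k^{1+1/(e+1)}.
\]
By Lemma \ref{Lem:Descent}(2), two of these polynomials have the same image in $\cO(T)/\mathfrak{m}^M$. Their difference $P$ has size at most $(e+2)k$, and $P_T$ is a nonzero element of $\mathfrak{m}^M$.

Put $n=m(P)+o(P)$. The series $P_T$ has a term of degree $o(P)$ whose coefficient has valuation $m(P)$, so $n \ge M$. On the other hand, Propositions \ref{Prop:Zero} and \ref{Prop:Height} give
\[
n \ll k+m(P) \ll k\log(n+2).
\]
Hence $M/\log(M+2) \le n/\log(n+2) \ll k$, which is false for large $k$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{Thm:Algebraicity}]
It remains to show that $y^{\can} \in Y(W)$ for every ordinary $y \in Z(\ovfp)$. Take a chart $U=\spec R$ containing $y$ and $z$, and let $f \in R$ vanish on $T$. For every $m \ge 0$ the element $\delta^m(f) \in \widehat{R}$ also vanishes on $T$. Its reduction modulo $p$ then vanishes on $Z^{/z}$, hence on the irreducible variety $Z \cap U$, and in particular at $y$. Evaluation at $y^{\can}$ commutes with $\delta$, so $\delta^m(f(y^{\can})) \in pW$ for all $m$. By \eqref{Eq:Delta}, the element $f(y^{\can}) \in W$ is not $p^m$ times a unit for any $m$. It is therefore zero.
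\end{proof}

\section{Hecke-stable subschemes near an ordinary point} \label{Sec:Local}
We return to the Shimura variety $\Sh$. In Section \ref{Sec:Stabiliser} we show that formal completions of Hecke-stable subschemes are stable under $[a]$ for $a$ close to $1$. We draw a consequence in characteristic $p$ in Section \ref{Sec:Rigidity}, and one in mixed characteristic in Section \ref{Sec:TorsionLift}.

\subsection{Local stabilisers} \label{Sec:Stabiliser}
The following is the part of the local stabiliser principle of Chai--Oort \cite[Thm.~9.5]{CO} that we need, compare \cite[Sec.~6.1]{vH}.
\begin{Prop} \label{Prop:Stabiliser}
Let $Z \subset \Sh_W$ be a Hecke-stable closed subscheme, let $y \in Z(\ovfp)$ be ordinary, and put $z=\iota(y)$. Then the scheme-theoretic image of $Z^{/y} \to \Ag^{/z}$ is stable under $[a]$ for all $a$ in an open subgroup of $\zp^{\times}$.
\end{Prop}
\begin{proof}
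Lift $y$ to $\tilde{y} \in \Sh_{\infty}(\ovfp)$, and write $\tilde{z}=\iota(\tilde{y})=(A_z,\lambda,\eta)$. Using $\eta$, we let the self quasi-isogenies of $A_z$ act on $V \otimes \afp$. Choose $q$ as in Section \ref{Sec:Torus} with $y \in \Sh(\mathbb{F}_q)$. The $q$-Frobenius of $\ovfp$ moves $\tilde{y}$ by an element of $K^p$, and it moves $\tilde{z}$ by $\pi \in \mathcal{K}^p$. Since $\mathcal{K}^p$ acts freely, we get $\pi \in K^p$. Hence $I_{\Q_{\ell}} \subset G_{\Q_{\ell}}$ for all $\ell \neq p$, and $I(\Q) \subset G(\afp)$.

Let $\Gamma=I(\Q) \cap \GL(T_pB)$. Its elements are prime-to-$p$ self quasi-isogenies of $A_z$ that preserve $\lambda$ up to $\Z_{(p)}^{\times}$, so they fix $\tilde{z}$. Thus $\Gamma$ acts on the completion of $\Ag_{\infty,W}$ at $\tilde{z}$, which is $\Ag^{/z}$ by (S2). A deformation $A$ with identification $\beta:A_{\ovfp} \to A_z$ carries the level structure $\beta^{-1}\eta$, and $\gamma \in \Gamma$ changes this to $\beta^{-1}\gamma\eta$. This amounts to replacing $\beta$ by $\gamma^{-1}\beta$. So, up to inversion, $\Gamma$ acts as in Section \ref{Sec:Classical}.

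The group $\Gamma$ permutes the fiber of $\Sh_{\infty}(\ovfp)$ over $\tilde{z}$. This fiber is finite: it injects into $\iota^{-1}(z)$, because $K^p$ acts freely on $\Ag_{\infty}$. So a subgroup $\Gamma' \subset \Gamma$ of finite index fixes $\tilde{y}$. It acts on the completion at $\tilde{y}$ of the inverse image of $Z$, which is $Z^{/y}$. The image of $Z^{/y}$ in $\Ag^{/z}$ is therefore stable under $\Gamma'$, and by continuity under the closure of $\Gamma'$ in $I(\qp)$. The closure of $\Gamma$ is open by Theorem \ref{Thm:WA}, hence so is the closure of $\Gamma'$. By Lemma \ref{Lem:Torus}(1), the latter contains $\nu(a)$ for all $a$ close to $1$.
\end{proof}

\subsection{Rigidity} \label{Sec:Rigidity}
The next result is the simplest case of Chai's rigidity theorem \cite[Thm.~4.3]{Chai08}. The idea of the proof, that $t$ and $t^{p^n}$ behave like independent variables, is also his.
\begin{Prop} \label{Prop:Rigidity}
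Let $D$ be a nonempty formally smooth closed formal subscheme of $\gm^r$ over $\ovfp$. If $D$ is stable under $[1+p^n]$ for all large $n$, then $D$ is a formal subtorus.
\end{Prop}
\begin{proof}
Parametrise $D$ by an $r$-tuple $\theta(t)$ of power series in $t=(t_1,\dots,t_e)$. To see that $D$ is closed under multiplication, let $f$ be a function vanishing on $D$ and expand
\[
f(\theta(t)\theta(t'))=\sum_{\alpha,\beta} c_{\alpha\beta}\,t^{\alpha}t'^{\beta}.
\]
Suppose that this is nonzero. Choose $c_{\alpha_0\beta_0} \neq 0$ for which the total degree $j=|\beta_0|$ is minimal. Take $n$ large and divisible enough that $p^n>|\alpha_0|$, that $D$ is stable under $[1+p^n]$, and that the coefficients of $\theta$ in degrees at most $j$ lie in $\mathbb{F}_{p^n}$. Modulo terms of degree at least $(j+1)p^n$ we have $\theta(t)^{p^n} \equiv \theta(t^{p^n})$, and so
\[
0=f\bigl(\theta(t)^{1+p^n}\bigr) \equiv \sum_{|\alpha|<p^n,\ |\beta|=j} c_{\alpha\beta}\,t^{\alpha+p^n\beta}.
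\]
The exponents on the right are distinct and have degree less than $(j+1)p^n$. Hence $c_{\alpha_0\beta_0}=0$, a contradiction.

It follows that each $D \cap \mu_{p^n}^r$ is a subgroup scheme of $\mu_{p^n}^r$. By Cartier duality, $D=\Hom(Q,\gm)$ for a quotient $Q$ of $\zp^r$. Since $D$ is formally smooth, $Q$ is torsion-free.
\end{proof}

\subsection{Torsion lifts} \label{Sec:TorsionLift}
Finally we need a point in the generic fiber of $\Sh$. The following is a weak form of results of Noot \cite{Noot} and Shankar--Zhou \cite{SZ}.
\begin{Prop} \label{Prop:TorsionLift}
Every ordinary $x \in \Sh(\ovfp)$ lifts to a point $x' \in \Sh(\cO_{\Omega})$ such that $\iota(x')$ is a $p$-torsion point of $\Ag^{/\iota(x)}$.
\end{Prop}
\begin{proof}
The morphism $[p] \circ \iota$ induces a finite ring map $\cO(\Ag^{/\iota(x)}) \to \cO(\Sh^{/x})$. By the lying-over theorem, it suffices to show that every $f$ in its kernel vanishes on the identity section.

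Since $\Sh$ is smooth, $\Sh^{/x}$ has a $W$-point; let $t$ be its image under $\iota$. Proposition \ref{Prop:Stabiliser} for $Z=\Sh_W$ shows that $f(t^{pa})=0$ for all $a \in \zp$ close to $1$. The multiplicative coordinates of $t^p$ lie in $1+p^2W$. So, also when $p=2$, the function
\[
a \mapsto f(t^{pa})=f(\exp(a \log t^p))
\]
on $\zp$ is given by a power series over $W$ whose coefficients tend to zero. It has infinitely many zeros, so it vanishes identically by Strassmann's theorem. Now set $a=0$.
\end{proof}

\section{Proof of the main theorem} \label{Sec:Proof}
We prove Theorem \ref{Thm:Ordinary} in Section \ref{Sec:Conclusion}. Section \ref{Sec:TateLinear} records a second application of Section \ref{Sec:Algebraicity}, which plays no role in that proof.

\subsection{Conclusion} \label{Sec:Conclusion}
\begin{proof}[Proof of Theorem \ref{Thm:Ordinary}]
Let $Z \subset \Sh_{\ovfp}$ be the reduced closure of $H(x)$. It is Hecke-stable by Section \ref{Sec:Stable}, and its ordinary locus is open and dense. Let $Z'$ be an irreducible component of $Z$. Choose an ordinary point $y \in Z'(\ovfp)$ that lies on no other component and for which $z=\iota(y)$ is a smooth point of the variety $\iota(Z')$. Since $\iota$ is finite, the scheme-theoretic image of $Z^{/y}$ is a closed formal subscheme of $\iota(Z')^{/z}$ of full dimension, so it equals $\iota(Z')^{/z}$. Propositions \ref{Prop:Stabiliser} and \ref{Prop:Rigidity} now show that $\iota(Z')$ is linear at $z$.

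Applying Theorem \ref{Thm:Algebraicity} to each $\iota(Z')$, we find a closed subset $Y \subset \Ag_{\Omega}$ with $\dim Y \le \dim Z$ that contains $\iota(y)^{\can}$ for all $y \in H(x)$. Let $Y' \subset \Ag_{\Omega}$ be the locus of points that receive, from a point of $Y$, an isogeny multiplying the polarisation by $p^2$. Such isogenies form a finite \'etale correspondence on $\Ag_{\Omega}$, so $Y'$ is closed and $\dim Y' \le \dim Z$.

Let $x'$ be as in Proposition \ref{Prop:TorsionLift}. Every $y' \in H(x')$ lifts a point $y \in H(x)$ and has the same $p$-divisible group as $x'$. The class of its connected-\'etale sequence is thus killed by $p$, that is, $\iota(y')$ is a $p$-torsion point of $\Ag^{/\iota(y)}$. By Lemma \ref{Lem:Torsion} we have $\iota(y') \in Y'$. So $H(x') \subset \iota^{-1}(Y')$, and Lemma \ref{Lem:CharZero} gives
\[
d \le \dim Y' \le \dim Z.
\]

As $\Sh_{\ovfp}$ is smooth of dimension $d$, it has a connected component $S_0$ contained in $Z$. Let $S_1$ be any connected component. By (S3), some Hecke correspondence over $\ovfp$ has a connected component whose two projections land in $S_0$ and $S_1$. These projections are finite \'etale, hence surjective onto $S_0$ and $S_1$. Since $Z$ is Hecke-stable, it contains $S_1$. Therefore $Z=\Sh_{\ovfp}$.
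\end{proof}

\subsection{Consequences for Tate-linear subvarieties} \label{Sec:TateLinear}
By the \emph{reduction} of a subvariety of $\Ag_{\Omega}$ we mean the special fiber of its closure in $\Ag_{\cO_{\Omega}}$. The following is Chai's conjecture, in the form stated in the introduction of \cite{JiangII}.
\begin{Cor} \label{Cor:TateLinear}
Let $Z \subset \Ag_{\ovfp}$ be an irreducible closed subvariety that is linear at an ordinary point. Then $Z$ is an irreducible component of the reduction of a special subvariety of $\Ag_{\Omega}$.
\end{Cor}
\begin{proof}
We use the notation of Section \ref{Sec:Algebraicity}. Let $Y_1 \subset Y_{\Omega}$ be the Zariski closure of the torsion points of $T$. The first step in the proof of Proposition \ref{Prop:Height} works over any finite extension of $W$, and shows that a nonzero element of the domain $\cO(T) \otimes_W \Omega$ is nonzero at some torsion point. So the ideal of $Y_1$ in $R \otimes \Omega$ is the kernel of the map to $\cO(T) \otimes_W \Omega$. Hence $Y_1$ is irreducible, and its reduction contains $Z^{/z}$ and therefore $Z$. By Proposition \ref{Prop:Dimension} this reduction has dimension at most $e$, so $Z$ is one of its components.

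The torsion points are CM points, by Lemma \ref{Lem:Torsion} and the proof of Lemma \ref{Lem:Torus}. An irreducible closed subvariety of $\Ag_{\mathbb{C}}$ with a Zariski dense set of CM points is special, by Tsimerman's theorem \cite{Tsimerman}. Thus $Y_1$ is special.
\end{proof}

\end{document}
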